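\documentclass[12pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{corollary*}{Corollary}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}
\newcommand{\OO}{\mathbb O}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sL}{\mathsf L}
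\newcommand{\sP}{\mathsf P}
\newcommand{\spl}{\mathsf s}
\newcommand{\mer}{\mathsf m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\dd}{\mathbf d}

\title{The Derived $l$-Modular Category of Finite $\GL_n$\\ and the Hilbert Scheme of Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q=p^r$ and let $l\neq p$ be any prime. We show that the bounded derived category of representations of $\GL_n(\mathbb F_q)$, in characteristic $l$ or over an $l$-adic ring, is the category of graded matrix factorisations of one explicit function on a smooth variety. The critical locus of this function is the scheme of Frobenius-fixed points on the Hilbert scheme of $n$ points of $T^*\Gm$. No condition is placed on $l$ or on the defect groups. The unipotent blocks correspond to the connected components of the unipotent part of this locus. In particular we obtain a geometric description of the perfect complexes over the finite dg Schur algebra of Berry.
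\end{abstract}

\section{Introduction}

Let $q=p^r$, let $G_n=\GL_n(\mathbb F_q)$, and let $R$ be an algebraically closed field of characteristic $l>0$ with $l\neq p$. Dipper and James \cite{DJ} expressed the decomposition numbers of $G_n$ through $q$-Schur algebras. However, the Schur algebra only describes a quotient of the unipotent part of $RG_n$ \cite{Tak}, and the same happens for $p$-adic $\GL_n$ \cite{Vig}. In \cite{Ber}, Berry recovered the whole unipotent category at the derived level, in both settings. It is the category of perfect complexes over a dg Schur algebra, which for $G_n$ is the derived endomorphism algebra of the sum $V_f$ of the permutation modules on partial flags. That paper raises the problem of describing such perfect complexes explicitly.

For a block of $G_n$ with abelian defect groups, the derived category is known: Chuang and Rouquier \cite{CR} proved Brou\'e's conjecture, which identifies it with that of a local block. Starting from the local block in large characteristic, Rouquier and Dudas related these categories to Hilbert schemes of points on surfaces \cite[Section 6]{Rou}, and Rouquier announced a derived equivalence between a principal block and a deformation of the Hilbert scheme \cite{Rou2}. For non-abelian defect groups Brou\'e's conjecture does not apply, and finding a structural statement for general blocks is singled out in \cite{Rou} as a major open problem. For arbitrary $l$, the available descriptions present the derived category as a categorical trace of a Hecke category \cite{Ete,Zhu}.

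In this paper we give a commutative model for all blocks of $G_n$ at once. Let $\OO$ be a complete discrete valuation ring with residue field $R$, whose fraction field $K$ has characteristic $0$ and contains the $p|G_n|$-th roots of unity. Let $\Lambda$ be one of $\OO$, $R$, $K$. Put $V=\Lambda^n$, $\sG=\GL(V)$ and $\fg=\End(V)$. On
\[
X=\{(\phi,\tau,Y,v,w)\}=\sG\times\sG\times\fg\times V\times V^*
\]
consider the function
\[
W=\tr\bigl(Y(\phi\tau-\tau^q\phi)\bigr)+w(\phi-1)v .
\]
Let $X^{\rm st}$ be the open set where $v$ generates $V$ under $\phi,\tau,Y$. The group $\sG$ acts freely on it. The quotient $M=X^{\rm st}/\sG$ is a vector bundle over an open subset of Nori's noncommutative Hilbert scheme, and so is smooth and quasi-projective. We give $Y$ and $w$ degree $2$, and write $\MF(M,W)$ for the category of graded matrix factorisations.

The $q$-th power map of $\Gm$ lifts to $T^*\Gm=\Gm\times\mathbb A^1$ as $F(t,y)=(t^q,q^{-1}t^{1-q}y)$. Let $\Hilb^F\subseteq\Hilb^n(T^*\Gm)$ parametrise the subschemes on which $F$ restricts to an automorphism, and let $N\subseteq\Hilb^F$ be the locus where $y$ is nilpotent.

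\begin{theorem}[Main Theorem]\label{main}
The critical scheme of $W$ on $M$ is $\Hilb^F$, and there is a $\Lambda$-linear triangulated equivalence
\[
\MF(M,W)\simeq D^b_{fg}(\Lambda G_n).
\]
It identifies the objects supported in $N$ with the perfect complexes.
\end{theorem}

\begin{corollary*}[Corollary \ref{blocks}]
Over $R$, the perfect complexes over the finite dg Schur algebra are the matrix factorisations supported where $\tau$ is unipotent. The connected components of this part of $\Hilb^F$ correspond to the unipotent blocks.
\end{corollary*}

The proof compares two generators. On the side of $G_n$ we use the sum of the degenerate Gelfand--Graev representations, with endomorphism algebra $B$. On the side of $M$ we use a sum of direct images from spaces of flags, with derived endomorphism algebra $C$. We show that $C$ is a symmetric $\OO$-order in degree $0$ (Proposition \ref{C}). A computation at generic Langlands parameters gives a homomorphism $B\to C$, which we show is bijective over $K$. It is then bijective over $\OO$, because both orders are self-dual and they agree on a corner of each block. An induction along the dominance order, like the one in \cite{Ber}, passes from perfect complexes to the whole derived category.

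Several ingredients come from elsewhere. The function $W$ is a Frobenius twist of the kind of potential used by Oblomkov and Rozansky \cite{OR} to relate braids to Hilbert schemes; see \cite{HL} for the corresponding picture for character sheaves in characteristic $0$. Our flag objects are framed versions of the coherent Springer sheaves of \cite{Hel,BCHN}. The weight argument of Lemma \ref{local} is that of Teleman \cite{Tel} and Halpern-Leistner \cite{Hal}. The charts of Section \ref{geometry} imitate those of Haiman \cite{Hai}, and the comparison of self-dual lattices is modelled on \cite{LS}.

We treat only the finite groups, and make no claim about the $p$-adic block. It would be interesting to know whether other finite reductive groups have models of this kind.

\section{Matrix Factorisations and Classical Generators}

Let $U$ be a smooth quasi-projective $\Lambda$-scheme with commuting actions of $\Gm$ and of a product $\sH$ of general linear groups. We call $\Gm$-weights \emph{degrees}, and assume that $\mu_2\subseteq\Gm$ acts trivially on $U$. Let $W$ be an $\sH$-invariant function of degree $2$.

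\begin{definition}
A factorisation is an equivariant quasi-coherent sheaf with an $\sH$-invariant linear endomorphism $d$ of degree $1$ such that $d^2=W$. When $W=0$, the complex $R\Gamma_{\sH}(U,E)$ is obtained by resolving $E$ by factorisations with injective underlying sheaves, taking invariant sections, and totalising with direct sums.

We write $\MF_{\sH}(U,W)$ for the idempotent completion of the triangulated category of coherent factorisations, with $\RHom(E,E')=R\Gamma_{\sH}(U,E^\vee\otimes E')$. Duals and tensor products are derived, and we omit $\sH$ when it is trivial.
\end{definition}

See \cite{Seg,EP} for this formalism. Coherent factorisations have finite locally free resolutions, and short exact sequences give triangles. Derived functors are computed on the underlying sheaves, so base change and Grothendieck duality hold. A sheaf $E$ killed by $W$ is a factorisation with $d=0$. By truncating a resolution, its derived pullback along a map $g$ is an iterated extension of the sheaves $L_ig^*E[i]$.

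Suppose for now that $\sH$ is trivial. The support of an object is the complement of the largest $\Gm$-stable open set on which it vanishes. It lies in the critical locus, since derivatives of $W$ are locally null-homotopic. If $\delta$ is a homogeneous section of an equivariant line bundle $\mathcal L$, then, absorbing the degree of $\delta$ into $\mathcal L$,
\begin{equation}\label{colim}
\Hom_{\{\delta\neq0\}}(E,E')=\varinjlim_m\Hom(E\otimes\mathcal L^{-m},E').
\end{equation}
We write $\langle\,\cdot\,\rangle$ for the triangulated subcategory, closed under summands, that a set of objects classically generates.

\begin{lemma}\label{support}
Let $T\subseteq U$ be a closed $\Gm$-stable subscheme on which $W$ vanishes. The objects supported in $T$ are classically generated by the graded coherent sheaves on $T$.
\end{lemma}

\begin{proof}
Choose homogeneous sections of powers of an ample equivariant line bundle with common zero set $T$. By \eqref{colim}, a power of each kills any object $E$ supported in $T$. So $E$ is a summand of its tensor product with the Koszul complex on suitable powers. This product is classically generated by coherent factorisations killed by a power of the ideal of $T$. Filtering these by powers of the ideal, and then by $\ker d$, leaves sheaves on $T$ with $d=0$.
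\end{proof}

\begin{lemma}\label{duality}
Suppose $\omega_U[\dim U/\Lambda]\cong\cO_U$ as graded sheaves, and let $E$ be supported in a closed $\Gm$-stable subscheme $T$ that is proper over $\Lambda$. Then $\RHom(E,E)$ is perfect over $\Lambda$, and has a graded-symmetric trace for which the composition pairing is perfect.
\end{lemma}

\begin{proof}
For $\cK\in\MF(U,0)$ there is a natural pairing
\[
R\Gamma_T(U,\cK)\otimes R\Gamma(U,\cK^\vee)\to R\Gamma_T(U,\cO_U)\to\Lambda .
\]
When $\cK$ is a coherent sheaf on $T$, this is a perfect pairing of perfect complexes by Grothendieck duality. By Lemma \ref{support} the same holds for every $\cK$ supported in $T$. Take $\cK=E^\vee\otimes E$, and use the symmetry of the supertrace.
\end{proof}

Now let $\sH$ be arbitrary and let $\sigma$ be a cocharacter of $\sH$. We call $\sigma$-weights simply \emph{weights}, and use superscripts $+,0,-$ for the parts of positive, zero and negative weight. Let $\sL$ be the centraliser of $\sigma$, and let $\sP$ be the parabolic of non-negative weights.

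\begin{lemma}\label{local}
Let $Z\subseteq U^\sigma$ be open and $\sL\times\Gm$-stable, with attracting scheme $Z^+$. Suppose that $S=\sH\times_{\sP}Z^+\to U$ is a locally closed embedding, with normal bundle $\cN$ of rank $c$. Let $E\in\MF_{\sH}(U,0)$, and suppose that the components of $E|_Z\otimes\det\cN$ of positive weight are zero objects. Then the equivariant local cohomology of $E$ along $S$ is
\[
R\Gamma_{\sL}\bigl(Z,(E|_Z\otimes\det\cN)^0\bigr)[-c],
\]
linearly over invariant functions.
\end{lemma}

\begin{proof}
Take $E$ locally free. Filtering by the order of the pole along $S$ gives the pieces
$R\Gamma_{\sP}(Z^+,E\otimes\det\cN\otimes(\mathrm{Sym}^j\cN^*)^*)[-c]$.
Push forward along the affine map $Z^+\to Z$, and filter by powers of the ideal of $Z$. Compute the cohomology of the unipotent radical of $\sP$ by normalised Hochschild cochains. As $\sigma$ is central in $\sL$, only weight zero contributes, and there all three filtrations are finite.

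The resulting pieces are tensor products of $E|_Z\otimes\det\cN[-c]$ with bundles built from three sources: $\cN|_Z=T_U^-/(\mathrm{Lie}\,\sH)^-$, the conormal bundle of $Z$ in $Z^+$, and the augmentation ideal of the unipotent radical. All three have negative weights. So only the piece containing none of them survives.
\end{proof}

\section{The Gelfand--Graev Progenerator of Finite \texorpdfstring{$\GL_n$}{GLn}}

In this section $\Lambda=\OO$. Write $\times$ for Harish-Chandra induction and $\Gamma_a$ for the Gelfand--Graev representation of $G_a$. For a composition $\lambda$ of $n$, put $\Gamma_\lambda=\Gamma_{\lambda_1}\times\Gamma_{\lambda_2}\times\cdots$. These modules are projective.

\begin{definition}
Put $\Gamma=\bigoplus_\lambda\Gamma_\lambda$ and $B=\End(\Gamma)$, and let $e_\lambda\in B$ be the projection onto $\Gamma_\lambda$.

A \emph{type} is an orbit $c$ of $\alpha\mapsto\alpha^q$ on the roots of unity in $\bar K$ of order prime to $p$. Write $d_c$ for its size, and $Q_c=q^{d_c}$. We identify the semisimple classes of $G_a$ with the families $s=(m_c)$ satisfying $\sum m_cd_c=a$.

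Let $E_a$ be the coordinate ring of the scheme of monic polynomials of degree $a$, with invertible constant term, that are unchanged on raising their roots to the $q$-th power. Put $E_\lambda=\bigotimes_iE_{\lambda_i}$.
\end{definition}

We use the following known facts.
\begin{enumerate}
\item[(G1)] The standard intertwiners $\theta_{a,b}:P\times P'\to P'\times P$, for modules $P,P'$ of $G_a,G_b$, are natural isomorphisms and satisfy the braid relations \cite{HoL2,JS}.
\item[(G2)] The functor $\Wh=\Hom(\Gamma_\bullet,-)$ is monoidal: the open Bruhat cell gives an associative isomorphism $\Wh(P)\otimes\Wh(P')\cong\Wh(P\times P')$. In particular the Harish-Chandra restriction of $\Gamma_{a+b}$ is $\Gamma_a\boxtimes\Gamma_b$ \cite{Zel,DM}.
\item[(G3)] Over $K$, the cuspidal representations are indexed by types, and we denote them by the same letters. The endomorphism algebra of a product of cuspidals of class $s$ is the tensor product of the Hecke algebras of the $\mathfrak S_{m_c}$ with parameters $Q_c$ \cite{HoL1}. This product has a unique generic constituent $\pi_s$. We have $\Gamma_a\otimes K=\bigoplus_s\pi_s$, and by Green's degree formula
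\[
q^{\binom a2}\frac{\dim\pi_s}{|G_a|}=\prod_c\frac{Q_c^{\binom{m_c}2}}{(Q_c-1)(Q_c^2-1)\cdots(Q_c^{m_c}-1)} .
\]
\item[(G4)] The ring $E_a$ is finite free and reduced, and $\End(\Gamma_a)=E_a$, acting on $\pi_s$ by evaluation at $s$ \cite{Helm,LS}.
\end{enumerate}

For projective $G_a$-modules, $t(f)=q^{\binom a2}|G_a|^{-1}\tr(f)$ gives a perfect pairing between $\Hom(P,P')$ and $\Hom(P',P)$. In particular $B$ is a symmetric algebra. Write $t_a$ for this form on $E_a$.

Let $\gamma_{a,b}\in E_a\otimes E_b$ be the product of $\sum_{i+j=q-1}\alpha^i\beta^j$ over the roots $\alpha$ of the first polynomial and $\beta$ of the second. At $(s,s')$ the factors with $\alpha\neq\beta$ telescope to $1$, leaving $\prod_cQ_c^{m_cm'_c}$. So $\gamma_{a,b}$ is a unit.

\begin{definition}
The \emph{split} $\spl:\Gamma_{a+b}\to\Gamma_a\times\Gamma_b$ corresponds to $1\otimes1$ under (G2), so it freely generates its Hom space over $E_a\otimes E_b$. The \emph{merge} $\mer:\Gamma_a\times\Gamma_b\to\Gamma_{a+b}$ is defined by
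\[
t_{a+b}(\mer f\spl)=(t_a\otimes t_b)(\gamma_{a,b}f)\qquad(f\in E_a\otimes E_b).
\]
\end{definition}

By (G3), the idempotents of $E_a\otimes E_b\otimes K$ satisfy
\begin{equation}\label{binom}
\mer\,1_{s,s'}\,\spl=\prod_c\binom{m_c+m'_c}{m_c}_{Q_c}1_{s+s'}.
\end{equation}

\begin{proposition}\label{generators}
The algebra $B$ is generated by the $E_\lambda$ and by the products of splits and merges with identity maps.
\end{proposition}

\begin{proof}
Call a morphism \emph{good} if it is generated in this way. For a composition $\nu$ of $a$, an iterated split $\spl$ generates $\Hom(\Gamma_a,\Gamma_\nu)$ over $E_\nu$, by (G2). For the corresponding iterated merge, $f\mapsto t_a(\mer f\spl)$ differs from $\bigotimes t_{\nu_i}$ by a unit of $E_\nu$. By duality, $\mer$ generates $\Hom(\Gamma_\nu,\Gamma_a)$. So both these spaces are good.

The Mackey formula writes $\Hom(\Gamma_\lambda,\Gamma_\mu)$ as a direct sum over double cosets, that is, over matrices $(a_{ij})$ with row sums $\lambda$ and column sums $\mu$. By (G2), a summand is spanned by composites $\Gamma_\lambda\to\Gamma_\nu\to\Gamma_{\nu'}\to\Gamma_\mu$, where $\nu$ and $\nu'$ list the entries by rows and by columns. The outer maps are products of maps of the kinds just treated, and the middle map is a composite of intertwiners. So it suffices to show that $\theta_{a,b}:\Gamma_a\times\Gamma_b\to\Gamma_b\times\Gamma_a$ is good. We use induction on $a+b$.

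Let $h$ be the composite $\spl\mer:\Gamma_a\times\Gamma_b\to\Gamma_{a+b}\to\Gamma_b\times\Gamma_a$. Its component on the antidiagonal matrix is $\theta_{a,b}f$ for some $f\in E_a\otimes E_b$. Its other components involve only smaller intertwiners, so they are good. It remains to show that $f$ is a unit.

Consider the functional $g\mapsto t(\theta_{b,a}hg)$ on $E_a\otimes E_b$. By (G1), $\theta_{b,a}\spl$ is a unit multiple of the split into $\Gamma_a\times\Gamma_b$. So by cyclicity of $t$ and the definition of $\mer$, the functional generates the dual of $E_a\otimes E_b$. On the other hand, $t$ only sees the component on the trivial double coset, to which only the antidiagonal component of $h$ contributes. The functional is therefore $g\mapsto t(\theta_{b,a}\theta_{a,b}fg)$, a multiple of $f$. Hence $f$ is a unit.
\end{proof}

We next realise these generators by operators on symmetric functions. Put
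\[
\mathbf P_a=\prod_s\bigotimes_cK[x_1^{\pm1},\dots,x_{m_c}^{\pm1}]^{\mathfrak S_{m_c}},\qquad \mathbf P_\lambda=\bigotimes_i\mathbf P_{\lambda_i}.
\]
The $\bar K$-points of $\mathbf P_a$ are the multisets $\rho$ of pairs $(c,x)$, with $x\in\bar K^\times$, whose types have total size $a$. Define
\begin{equation}\label{kappa}
\kappa(\rho_1,\rho_2)=\prod_c\ \prod_{(c,x)\in\rho_1}\ \prod_{(c,x')\in\rho_2}\frac{x-Q_cx'}{x-x'} .
\end{equation}

\begin{proposition}\label{theta}
There is a monoidal functor $\Theta$ from representations over $K$ to vector spaces, with $\Theta(\Gamma_\lambda)=\mathbf P_\lambda$, such that $B$ acts $\mathbf P_n$-linearly, $E_\lambda$ acts by multiplication, and
\[
(\spl f)(\rho_1,\rho_2)=f(\rho_1\sqcup\rho_2),\qquad
(\mer f)(\rho)=\sum_{\rho=\rho_1\sqcup\rho_2}\kappa(\rho_1,\rho_2)f(\rho_1,\rho_2).
\]
\end{proposition}

\begin{proof}
It suffices to define $\Theta$ on words $c_1\times\dots\times c_k$ in cuspidals. For $c\neq c'$, rescale the intertwiner $c\times c'\to c'\times c$ so that it acts on Whittaker lines as the flip. On $c\times c$, take the endomorphism acting by $Q_c$ on the generic constituent and by $-1$ on the other. Write $T_i$ for these maps in positions $i,i+1$.

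By (G1) and (G3), the $T_i$ satisfy the braid relations, with $T_i^2=1$ for distinct neighbours and $(T_i-Q_c)(T_i+1)=0$ for equal ones. By the dimensions in (G3), this is a presentation of the category of words.

Send a word of length $k$ to $K[x_1^{\pm1},\dots,x_k^{\pm1}]$. Let $T_i$ act as the transposition $s_i$ for distinct neighbours, and as the Demazure--Lusztig operator
\[
f\mapsto(1+s_i)\Bigl(\frac{x_i-Q_cx_{i+1}}{x_i-x_{i+1}}f\Bigr)-f
\]
for equal ones. The relations hold, and these operators commute with functions symmetric in the variables of each type. Sending Whittaker lines to constants defines a monoidal transformation $\Wh\to\Theta$.

The representation $\pi_s$ is the image of the Hecke symmetriser, so $\Theta(\pi_s)$ consists of the symmetric functions. Thus $\Theta(\Gamma_a)=\mathbf P_a$, with $1$ corresponding to the identity of $\Gamma_a$. The split is $\mathbf P_{a+b}$-linear and sends $1$ to $1$, which gives the first formula.

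On $\pi_s\times\pi_{s'}$ the merge is a multiple of the symmetriser. By the Hall--Littlewood formula \cite[III.1]{Mac}, it is thus a multiple of the stated operator. Both send $1$ to the product of binomial coefficients in \eqref{binom}, so they agree.
\end{proof}

\section{The Frobenius-Fixed Hilbert Scheme}\label{geometry}

Let $\Lambda$ be arbitrary again. Put $y=Y\phi$, and write $\chi_g$ for the characteristic polynomial of $g$.

\begin{proposition}\label{crit}
The critical scheme of $W$ over $\Lambda$ is $\Hilb^F$. At a subscheme $\xi$ we have $V=\cO_\xi$, $v=1$, $w=0$ and $\phi=F^*$, while $\tau$ and $y$ are the two coordinates. The map $\chi_y:\Hilb^F\to\mathbb A^n$ is proper. In particular $N$ is proper over $\Lambda$.
\end{proposition}

\begin{proof}
Suppose first that $\chi_\tau=\chi_{\tau^q}$ over a $\Lambda$-algebra $A$. Then $t\mapsto t^q$ is an endomorphism of $A[t]/\chi_\tau$. At each geometric point it permutes the roots and has non-zero derivative, so it is an automorphism. Hence $\tau\in A[\tau^q]$.

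Put $y'=\phi y\phi^{-1}$. The critical equations are equivalent to
\[
\phi\tau=\tau^q\phi,\quad \phi v=v,\quad w\phi=w,\quad [\tau,y]+vw=0,\quad y=\sum_{i+j=q-1}\tau^iy'\tau^j .
\]
At a geometric point let $V'$ be the subspace generated by $v$ under $\tau,y$. Then $\phi V'$ is generated by $v$ under $\tau^q,y'$, so it is stable under $\tau$ and $y$. Thus $V'\subseteq\phi V'$, so $V'$ is $\phi$-stable, and $V'=V$.

So $(\tau,y,v,w)$ is a stable solution of the ADHM equation, and hence $w=0$ and $[\tau,y]=0$. We recall why this holds over any base. Over an algebraically closed field, two matrices with commutator of rank at most one can be triangularised together. So $wav=\tr(avw)=0$ for every word $a$ in $\tau,y$, and $w=0$. The scheme of stable solutions is smooth over $\mathbb Z$, hence reduced, so $w$ vanishes on it.

Thus $V=\cO_\xi$ for a point $\xi$ of the Hilbert scheme. As $y'$ commutes with $\tau^q$, it commutes with $\tau$, and the last equation reads $y'=q^{-1}\tau^{1-q}y$. So $\phi=F^*$. Conversely, any point of $\Hilb^F$ gives a solution.

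By the first paragraph, $\Hilb^F$ is cut out by the closed conditions $F(\xi)\subseteq\xi$ and $\chi_\tau=\chi_{\tau^q}$. Properness follows from that of the Hilbert--Chow map and the finiteness of $E_n$.
\end{proof}

The cohomology sheaves of $E^\vee\otimes E'$ are coherent and supported on $\Hilb^F$. So for $E,E'\in\MF(M,W)$, the graded module $\Hom^*(E,E')$ is finitely generated over the coefficients of $\chi_y$, which have positive degree. In particular it is bounded below. If $E$ is supported in $N$, it is finitely generated over $\Lambda$.

For a vector bundle $\mathcal A$, write $\dd(\mathcal A)=\det(\mathcal A)^{-1}[\operatorname{rk}\mathcal A]$. This is multiplicative in exact sequences.

\begin{definition}
Let $\Fl_\lambda$ be the variety of flags $V=V^0\supset V^1\supset\cdots$ whose $i$-th \emph{step} $V^{i-1}/V^i$ has rank $\lambda_i$. Let $\fp\subseteq\fg$ be the bundle of stabilisers, and put $\ft=\fg/\fp$.

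On the subscheme of $\Fl_\lambda\times X$ where $\phi$ and $\tau$ preserve the flag, $\mathcal E=\fp\oplus V$ has the section $(\phi\tau-\tau^q\phi,(\phi-1)v)$, and $\mathcal E^*$ has the section $(Y,w)$. Let $\cK_\lambda$ be the Koszul factorisation $\bigoplus_i\wedge^i\mathcal E^*[i]$, whose differential is contraction with the first plus multiplication by the second.

Let $\cF_\lambda$ be the direct image of $\cK_\lambda$ on $X$, or its restriction to $M$. Put $\cF=\bigoplus_\lambda\cF_\lambda$. Omitting $V$, $v$ and $w$ gives \emph{unframed} versions $X^0$ and $\cF_\lambda^0$.
\end{definition}

The section $(Y,w)$ is regular. Its zero locus $L_\lambda$ is given by $YV^{i-1}\subseteq V^i$ and $w=0$. Thus
\begin{equation}\label{line}
\cK_\lambda\cong\cO_{L_\lambda}\otimes\dd(\mathcal E),
\end{equation}
and $\cF_\lambda$ is supported in $N$. Invariant functions of $(\phi,\tau)$ on the steps act on $\cF_\lambda$ by multiplication. We call the coefficients of the characteristic polynomials of $\tau$ on the steps, and the inverses of their constant terms, \emph{step functions}.

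For a partition $\lambda$, let $N_\lambda\subseteq N$ be the locus where $\dim y^{i-1}V/y^iV=\lambda_i$ for all $i$. Order the partitions totally by increasing $n(\lambda)=\sum(i-1)\lambda_i$, breaking ties arbitrarily. More dominant partitions then come earlier, so $N_{\leq\lambda}=\bigcup_{\mu\leq\lambda}N_\mu$ is closed. On $L_\lambda$ we have $y^iV\subseteq V^i$, so $\cF_\lambda$ is supported in $N_{\leq\lambda}$.

\begin{definition}
For a partition $\lambda$, put $b_{ij}=\tau^jy^{i-1}v$ for $0\leq j<\lambda_i$. Let $\delta_\lambda$ be the wedge product of these vectors, a section of $\det V$ of degree $2n(\lambda)$. Put $M_\lambda=\{\delta_\lambda\neq0\}$.
\end{definition}

Coordinates on $M_\lambda$ are given by the matrix entries of $\phi,\tau,y,w$ in the basis $(b_{ij})$, apart from those fixed by its definition. So $M_\lambda$ is the subset $\det\phi\det\tau\neq0$ of an affine space. An entry from $b_{ij}$ to $b_{i'j'}$ has degree $2(i-i')$ for $\phi$ and $\tau$, and $2(i-i'+1)$ for $y$. The entries of $w$ have positive degree. Let $u_1,\dots,u_k$ be the coordinates of positive degree.

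\begin{lemma}\label{chart}
On $M_\lambda$, the object $\cF_\lambda$ is a shift of the structure sheaf of $\{u=0\}$. Furthermore, $N_{\leq\lambda}\cap M_\lambda=N_\lambda\subseteq\{u=0\}$.
\end{lemma}

\begin{proof}
On $L_\lambda$ we have $b_{ij}\in V^{i-1}$. So over $M_\lambda$ the flag must be the coordinate flag, and the remaining equations of $L_\lambda$ are $u=0$. Now use \eqref{line}.

On $N_\lambda$, the space $y^{i-1}V/y^iV$ is generated by $y^{i-1}v$ under $\tau$, so the $b_{ij}$ form a basis. The flag $(y^iV)$ is stable under $\tau$ and $\phi$, so $u=0$. Finally, on $N\cap M_\lambda$ we have $\dim y^iV\geq\sum_{i'>i}\lambda_{i'}$. Hence only strata dominated by $\lambda$ meet $M_\lambda$.
\end{proof}

\begin{proposition}\label{generation}
The objects supported in $N_{\leq\lambda}$ are classically generated by the $\cF_\mu$ for partitions $\mu\leq\lambda$. In particular $\langle\cF\rangle$ is the category of objects supported in $N$.
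\end{proposition}

\begin{proof}
Write $\mathcal C_{\leq\lambda}$ for the objects supported in $N_{\leq\lambda}$, and $\mathcal C_{<\lambda}$ likewise. For $E\in\mathcal C_{\leq\lambda}$, the cone of a power of $\delta_\lambda$ on $E$ lies in $\mathcal C_{<\lambda}$. So by \eqref{colim}, restriction $\mathcal C_{\leq\lambda}/\mathcal C_{<\lambda}\to\MF(M_\lambda,W)$ is fully faithful.

Its image is supported in $\{u=0\}$, which is affine and regular. By Lemmas \ref{support} and \ref{chart}, the image therefore lies in $\langle\cF_\lambda|_{M_\lambda}\rangle$. The result follows by induction on $\lambda$.
\end{proof}

Let $\Fix_\lambda\subseteq\Hilb^F\cap M_\lambda$ be the subscheme where all coordinates of non-zero degree vanish. It parametrises the $F$-fixed ideals $\bigoplus_i(f_i)y^{i-1}$, where $f_i$ is monic of degree $\lambda_i$ and $f_{i+1}\mid f_i$. Here $f_i$ is the characteristic polynomial of $\tau$ on the $i$-th step. So the step functions generate the coordinate ring of $\Fix_\lambda$.

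Over $R$ or $K$, a point of $\bigsqcup_\lambda\Fix_\lambda$ assigns a partition to each orbit of $\alpha\mapsto\alpha^q$ on roots of unity of order prime to $p$, with total size $n$. These data also index the $l$-regular classes, respectively all the classes, of $G_n$. Hence
\begin{equation}\label{count}
\sum_\lambda|\Fix_\lambda(\Bbbk)|=\#\{\text{simple }\Bbbk G_n\text{-modules}\}\qquad(\Bbbk=R,K).
\end{equation}

\begin{lemma}\label{chartend}
The degree $0$ endomorphisms of $\cF_\lambda|_{M_\lambda}$ form the coordinate ring of $\Fix_\lambda$.
\end{lemma}

\begin{proof}
Write $W=\sum u_ig_i$ with $g_i$ homogeneous, and resolve $\cO_{\{u=0\}}$ by the corresponding Koszul factorisation. Its endomorphism complex is the Koszul complex of the $g_i$ on $\{u=0\}$, with generators of degree $1-\deg u_i<0$. Functions on $\{u=0\}$ have degree at most $0$. So $H^0$ is the ring of the $\Gm$-fixed locus, modulo the $g_i=\partial W/\partial u_i$ with $\deg u_i=2$. All other derivatives of $W$ have non-zero degree, so they vanish on the fixed locus.
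\end{proof}

\begin{lemma}\label{test}
Let $\Bbbk$ be the residue field of $\Lambda$ and let $z\in\Fix_\lambda(\Bbbk)$. There is an object $\mathcal S_z$ with $\Hom^*(\cF_\mu,\mathcal S_z)=0$ for all partitions $\mu<\lambda$, and such that $\Hom^*(\cF_\lambda,\mathcal S_z)$ is one-dimensional over $\Bbbk$, with the step functions acting through $z$.
\end{lemma}

\begin{proof}
Let $M_z\subseteq M_\lambda$ be the affine space over $\Bbbk$ on which the $u_i$ are free and the other coordinates take their values at $z$. Homogeneous functions of degree at most $0$ are constant on $M_z$. In particular the $g_i$ vanish there, since $z$ is critical, and so does $W$. Let $\mathcal S_z$ be the structure sheaf of the closure of $M_z$.

For $\mu<\lambda$, the function $\delta_\mu/\delta_\lambda$ has degree at most $0$. It vanishes at $z$, where $V$ is graded with pieces of dimensions $\lambda_i$. So the closure of $M_z$ misses $M_\mu$, and hence $N_\mu$. This gives the first claim. It also shows that $\Hom^*(\cF_\lambda,\mathcal S_z)$ may be computed on $M_\lambda$. There it is the cohomology of the Koszul complex of the $u_i$ on $\Bbbk[u]$.
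\end{proof}

\section{The Endomorphisms of the Geometric Generator}

Write $A_{\lambda\mu}$, $\tilde A_{\lambda\mu}$ and $C_{\lambda\mu}$ for the complex of morphisms from the flag object of $\lambda$ to that of $\mu$, computed on $X^0/\sG$, on $X/\sG$ and on $M$ respectively. Put $A=\bigoplus A_{\lambda\mu}$ and $C=\bigoplus C_{\lambda\mu}$. These complexes commute with change of $\Lambda$.

Let $\Par_a\subseteq\GL_a\times\GL_a$ be the scheme $\phi\tau=\tau^q\phi$ of tame Langlands parameters. We use two results about it.
\begin{enumerate}
\item[(P1)] Over $\mathbb Z[1/p]$, the scheme $\Par_a$ is reduced and is a flat complete intersection of relative dimension $a^2$ \cite{DHKM}.
\item[(P2)] Over $\mathbb Z_l$, its coordinate ring has no higher $\GL_a$-cohomology, and the invariants commute with base change \cite[Theorems VIII.0.2 and VIII.3.6]{FS}.
\end{enumerate}
Write $\tilde E_a$ for the invariants, and $\tilde E_\nu=\bigotimes_i\tilde E_{\nu_i}$. Using the Koszul factorisation in the first argument and \eqref{line} in the second, we see that the local endomorphism complex of $\cF^0_{(a)}$ is the Koszul complex of $\Par_a$. Hence $A_{(a)(a)}=\tilde E_a$, in degree $0$.

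By duality and base change, $\tilde A_{\lambda\mu}=R\Gamma_{\sG}(U,\cK_{\lambda\mu})$, where
\[
U=\Fl_\lambda\times\Fl_\mu\times X,\qquad \cK_{\lambda\mu}=\cK_\lambda^\vee\otimes\dd(\ft_\lambda)\otimes\cK_\mu .
\]
Here $\cK_\lambda$ is regarded as an object on $\Fl_\lambda\times X$. Restricting to $X^{\rm st}$ gives $C_{\lambda\mu}$, and the unframed version gives $A_{\lambda\mu}$.

Let $\sigma$ be a cocharacter of $\sG$. Each component of $U^\sigma$ is a product of schemes of the same form as $U$, one for each weight space of $V$. All of these are unframed, except possibly that of weight zero. Let $\cK^\sigma_\lambda$ and $\cK^\sigma_{\lambda\mu}$ be the corresponding exterior products.

\begin{lemma}\label{strata}
In the situation of Lemma \ref{local}, the local cohomology of $\cK_{\lambda\mu}$ along $S$ is $R\Gamma_{\sL}(Z,\cK^\sigma_{\lambda\mu})$.
\end{lemma}

\begin{proof}
We treat the framed case; in the unframed case omit $V$ throughout. The scheme $L_\mu$ is the zero locus in $\Fl_\mu\times X$ of a regular section of $\mathcal B=\ft_\mu^{\oplus2}\oplus\mathcal E^*$. On the fixed locus this section lies in $\mathcal B^0$, and is regular there. So the derived restriction of $\cO_{L_\mu}$ is an iterated extension of the sheaves $\cO_{L_\mu^\sigma}\otimes\wedge^i(\mathcal B^+\oplus\mathcal B^-)^*[i]$.

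The highest and lowest weights each occur once. Recall that the coordinates of $Y$ and $w$ have degree $2$, and that $\dd(\ft)\dd(\fp)=\dd(\fg)$. By \eqref{line}, the parts of $\cK_\mu|_Z$ of highest and lowest weight are therefore
\[
\cK^\sigma_\mu\otimes\dd(\ft_\mu^-)\dd(\fg^-)\dd(V^-)\quad\text{and}\quad\cK^\sigma_\mu\otimes\dd(\ft_\mu^+)\dd(\fg^+)\dd(V^+).
\]
Use the first for $\mu$ and the dual of the second for $\lambda$. The highest weight part of $\cK_{\lambda\mu}|_Z$ is then
\[
\cK^\sigma_{\lambda\mu}\otimes\dd(\ft_\lambda^-)\dd(\ft_\mu^-)\dd(\fg^-)\dd(V^-)\,\dd(\fg^+)^{-1}\dd(V^+)^{-1}.
\]

Now consider $\cN|_Z=T_U^-/\fg^-$. The directions of the flags, $\phi$, $\tau$ and $v$, modulo $\fg^-$, contribute the inverse of $\dd(\ft_\lambda^-)\dd(\ft_\mu^-)\dd(\fg^-)\dd(V^-)$ to $\det\cN[-c]$. The directions of $Y$ and $w$ are $(\fg^+)^*$ and $(V^+)^*$, placed in degree $-2$, and contribute $\dd(\fg^+)\dd(V^+)$.

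All the factors cancel. So the highest weight part of $\cK_{\lambda\mu}|_Z\otimes\det\cN[-c]$ is $\cK^\sigma_{\lambda\mu}$, of weight zero, and Lemma \ref{local} applies.
\end{proof}

\begin{proposition}\label{A}
The complexes $A_{\lambda\mu}$ and $\tilde A_{\lambda\mu}$ are concentrated in degree $0$. They have finite filtrations, linear over invariant functions, with quotients of the form $\tilde E_\nu$.
\end{proposition}

\begin{proof}
Stratify $\Fl_\lambda\times\Fl_\mu$ by $\sG$-orbits. Given a pair of flags, choose a splitting $V=\bigoplus V_{ij}$ of both, where $i$ and $j$ index their steps. Let $\sigma$ act on the $V_{ij}$ with positive weights, increasing strictly in the lexicographic order. Then $\sP$ contains the stabiliser of the pair and fixes the first flag.

Take $Z$ to be the component of $U^\sigma$ over the pair, so that $Z=\prod X^0(V_{ij})$. Then $S$ is a closed subscheme of the product of the orbit with $X$. Its fibre over the pair is given by $\phi,\tau\in\sP$, $Y\in\mathrm{Lie}\,\sP$ and $w=0$. So $S$ contains the part of $L_\lambda\cap L_\mu$ over the orbit, and $\cK_{\lambda\mu}$ vanishes outside $L_\lambda\cap L_\mu$. By Lemma \ref{strata} the orbit contributes $\tilde E_\nu$, where $\nu$ lists the ranks of the $V_{ij}$.
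\end{proof}

\begin{proposition}\label{C}
The complex $C$ is concentrated in degree $0$, where it is a symmetric algebra, finite and free over $\Lambda$.
\end{proposition}

\begin{proof}
In $\omega_M[\dim M]$, the directions of $\phi,\tau,v$ modulo $\sG$ contribute $\dd(\fg)\dd(V)$, and those of $Y,w$ contribute its inverse. So Lemma \ref{duality} applies. It therefore suffices to show that $C$ lies in degree $0$ when $\Lambda=R$. We use induction on $n$, the case $n=0$ being trivial.

Stratify $X\setminus X^{\rm st}$ by the codimension $k\geq1$ of the subspace $V'$ generated by $v$. Refine this on $U$ by the positions of the two flags relative to $V'$. Let $\sigma$ have weight $0$ on $V'$ and weight $-1$ on a complement. Each stratum is then of the form $S$, with
\[
Z=(\Fl_{\lambda'}\times\Fl_{\mu'}\times X^{\rm st}(V'))\times(\Fl_{\lambda''}\times\Fl_{\mu''}\times X^0(V/V')),
\]
where $\lambda'+\lambda''=\lambda$ and $\mu'+\mu''=\mu$. By Lemma \ref{strata} it contributes $C_{\lambda'\mu'}\otimes A_{\lambda''\mu''}$.

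By induction and Proposition \ref{A}, the local cohomology $J$ along the unstable locus lies in degree $0$. It is filtered by modules $C_{\lambda'\mu'}\otimes\tilde E_\nu$ with $|\nu|=k\geq1$. The triangle $J\to\tilde A_{\lambda\mu}\to C_{\lambda\mu}$ shows that $C_{\lambda\mu}$ lies in degrees $-1$ and $0$, and that $H^{-1}(C_{\lambda\mu})$ embeds in $J$.

Scaling $\phi$ grades $\tilde E_\nu$, and $\det\phi$ acts on $C_{\lambda'\mu'}\otimes\tilde E_\nu$ as an automorphism raising this grading by $k$. So no non-zero finite-dimensional subspace of $J$ is stable under $\det\phi$. As $H^{-1}(C_{\lambda\mu})$ is such a subspace, it is zero.
\end{proof}

We now regard $C$ as an ordinary algebra, with idempotents $e_\lambda$.

\begin{lemma}\label{corner}
Let $b\neq0$ be a central idempotent of $C$. There is a partition $\lambda$ such that $be_\lambda\neq0$ and $be_\lambda Ce_\lambda$ is generated by the step functions.
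\end{lemma}

\begin{proof}
By Proposition \ref{generation}, $b\cF_\lambda\neq0$ for some partition $\lambda$; take the first. Then $\Hom^*(\cF_\mu,b\cF_\lambda)=0$ for $\mu<\lambda$, so $\Hom^*(\mathcal C_{<\lambda},b\cF_\lambda)=0$. By \eqref{colim}, $\Hom(\cF_\lambda,b\cF_\lambda)$ is unchanged by restriction to $M_\lambda$. Now apply Lemma \ref{chartend}.
\end{proof}

\begin{lemma}\label{simples}
For $z\in\Fix_\lambda(\Bbbk)$, the $C$-module $\Hom^*(\cF,\mathcal S_z)$ has exactly one composition factor $D_z$ not killed by $e_\lambda$, counted with multiplicity. The $D_z$, as $\lambda$ and $z$ vary, are pairwise non-isomorphic.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{test}. That lemma also shows that $\lambda$ is the first partition whose idempotent does not kill $D_z$, and that the action of the step functions then determines $z$.
\end{proof}

\section{The Derived \texorpdfstring{$l$}{l}-Modular Category of Finite \texorpdfstring{$\GL_n$}{GLn}}

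We now take $\Lambda=\OO$ and compare $B$ with $C$. Tensoring with the Koszul factorisation of $w(\phi-1)v$ and restricting to $M$ gives a homomorphism $A\to C$. We first map $B$ to $A$.

Let $\Par_\lambda$ be the derived scheme of parameters with a stable flag, that is, the derived zero locus of the section $\phi\tau-\tau^q\phi$ of $\fp$. Let $\cV_\lambda$ be the direct image of its structure sheaf on $\Par_n$. A dg module over the Koszul algebra of $\Par_n$ gives a factorisation on $X^0$, by adjoining the coordinates of $Y$ and adding $Y\wedge$ to the differential. This defines an exact functor $\Psi$ on the bounded derived category of equivariant coherent sheaves on $\Par_n$, and $\Psi(\cV_\lambda)=\cF_\lambda^0$.

Suppose $\mu$ is obtained from $\lambda$ by adding two adjacent parts. Then there is a proper map $\pi:\Par_\lambda\to\Par_\mu$. By adjunction, both dualising complexes are the pullback of $\dd(\fg)$, since $\dd(\ft)\dd(\fp)^2\dd(\fp)^{-1}=\dd(\fg)$. So pullback and trace give maps
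\[
\spl:\cV_\mu\to\cV_\lambda,\qquad\mer:\cV_\lambda\to\cV_\mu .
\]

Call a parameter over $\bar K$ \emph{generic} if the eigenvalues of $\phi$ are distinct and no two have ratio $q$. This is the non-vanishing of an invariant function $\Delta$. A generic parameter has $\tau$ of finite order, and is a sum of distinct irreducibles. Each irreducible is determined by the type $c$ formed by the eigenvalues of $\tau$ and by the scalar $x=\phi^{d_c}$. So generic parameters give points $\rho$ of $\mathbf P_n$. The flags stable under $\rho$ are the ways of distributing its summands among the steps.

\begin{lemma}\label{generic}
Over the generic locus, $\cV_\lambda$ is the vector bundle of functions on stable flags. Its fibre at $\rho$ is thus that of $\mathbf P_\lambda$. After a choice of signs, $\spl$ and $\mer$ act on the fibres by the formulas of Proposition \ref{theta}. An element of $A$ is determined by its action on these fibres.
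\end{lemma}

\begin{proof}
Let $V_1,V_2$ be the two steps being merged, in order, and put $\mathfrak u=\Hom(V_2,V_1)$. The relative tangent complex of $\pi$ is $\mathfrak u\to\mathfrak u^2\to\mathfrak u$, with maps
\[
\xi\mapsto([\xi,\phi],[\xi,\tau]),\qquad(a,b)\mapsto a\tau-\tau^qa+\phi b-D(b)\phi,
\]
where $D(b)=\sum_{i+j=q-1}\tau^ib\tau^j$. Put $\Phi(b)=\phi^{-1}b\phi$. At a generic parameter $1-\Phi$ is invertible. If $1-\Phi D$ is also invertible, the complex is acyclic, with determinant
\[
\pm\det(1-\Phi D)/\det(1-\Phi).
\]
The sign depends only on the ranks.

Decompose $\mathfrak u$ into lines, using the irreducible summands and the eigenvalues $\alpha$ of $\tau$ on $V_1$ and $\beta$ on $V_2$. Then $\Phi$ permutes the lines in cycles. The operator $D$ acts by $(\alpha^q-\beta^q)/(\alpha-\beta)$, or by $q\alpha^{q-1}$ if $\alpha=\beta$. Around a cycle with $\alpha\neq\beta$ the product of these scalars is $1$, so the cycle cancels from the ratio.

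There is one cycle with $\alpha=\beta$ for each pair of summands $(c,x)$ of $V_1$ and $(c,x')$ of $V_2$. On it the product is $Q_c$, and $\Phi^{d_c}=x'/x$. So the ratio is $\kappa$ of \eqref{kappa}, which is non-zero by genericity.

Hence the maps $\pi$ are finite \'etale over the generic locus. The trivialisation of the dualising complex upstairs is $\pm\kappa$ times the pullback of the one downstairs. The trace of a finite \'etale map is summation over fibres, which gives the formula for $\mer$. The formula for $\spl$ is clear.

For the last claim, $\tilde E_\nu$ is flat and $\tilde E_\nu\otimes\bar K$ is reduced, by (P1). The points of the latter are semisimple parameters, which can be made generic by rescaling $\phi$ on each irreducible summand. So generic points are dense, and $\Delta$ is not a zero divisor. By Proposition \ref{A}, $A$ embeds in $A\otimes K[\Delta^{-1}]$.

On the affine scheme $\Par_{n,K}[\Delta^{-1}]$, every equivariant vector bundle is a summand of the trivial bundle attached to a representation of $\sG$. On these, $\Psi$ is fully faithful, by the computation of $A_{(n)(n)}$. So elements of $A\otimes K[\Delta^{-1}]$ are maps of vector bundles on a reduced scheme, and are determined by their fibres.
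\end{proof}

\begin{corollary}\label{iota}
There is a homomorphism $\iota:B\to A\to C$ that preserves the $e_\lambda$ and sends the coordinates of $E_\lambda$ to the step functions.
\end{corollary}

\begin{proof}
Both $B$, through $\Theta$, and $A$ act on the generic fibres, and the action of $A$ is faithful. By Lemma \ref{generic}, each generator in Proposition \ref{generators} acts as an element of $A$.
\end{proof}

Write $B_K$, $A_K$ and $C_K$ for the extensions to $K$. A word $\mathbf c=c_1\times\dots\times c_k$ is a summand of $\Gamma_\lambda\otimes K$, where $\lambda_i=d_{c_i}$. Let $1_{\mathbf c}\in E_\lambda\otimes K$ be its idempotent. Let $X_i\in1_{\mathbf c}A_K1_{\mathbf c}$ be multiplication by $\lambda_i^{-1}\tr(\phi^{\lambda_i})$, computed on the $i$-th step. It acts on generic fibres as $x_i$. So Lemma \ref{generic} gives the affine Hecke relation
\begin{equation}\label{hecke}
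T_iX_iT_i=Q_{c_i}X_{i+1}\qquad\text{when }c_i=c_{i+1}.
\end{equation}
The stability condition imposes one further relation.

\begin{lemma}\label{cyclotomic}
In $C_K$ we have $X_1=1_{\mathbf c}$.
\end{lemma}

\begin{proof}
Put $a=\lambda_1$. The triples $(\phi,\tau,v)$ of rank $a$ with $v$ cyclic form, modulo $\GL_a$, a smooth scheme of dimension $a^2+a$. Impose the $a^2+a$ equations $\phi\tau=\tau^q\phi$ and $\phi v=v$. Then $v$ is cyclic for $\tau$ alone, and $\phi$ is the automorphism $t\mapsto t^q$ of the quotient by $\chi_\tau$. So the zero scheme is $\operatorname{Spec}E_a$. It is finite, so the Koszul algebra of these equations has hypercohomology $E_a$.

At a stable point of $L_\lambda$, the image of $v$ in the first step is cyclic for $\phi,\tau$, because $Y$ acts there as zero. So on a neighbourhood of its support, $\cK_\lambda$ is a dg module over the pullback of this Koszul algebra. Thus invariant functions of the first step act on $\cF_\lambda$ through $E_a$. At the reduced point $c_1$ of $E_a\otimes K$ we have $\phi^a=1$.
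\end{proof}

\begin{proposition}\label{rational}
The map $\iota:B_K\to C_K$ is an isomorphism.
\end{proposition}

\begin{proof}
The algebra $B_K$ is Morita equivalent to $KG_n$. We first show that $\iota$ maps its centre into that of $C_K$. The idempotent $1_s\in B_K$ of the series $s$ maps to a polynomial in the coefficients of $\chi_\tau$, so its image is central.

Fix a type $c$ occurring in $s$. Let $g$ be a polynomial equal to $1$ on $c$ and to $0$ on all other types of size at most $n$. The invariant functions $z_j=d_c^{-1}\tr(\phi^{jd_c}g(\tau))$ are central in $A_K$ and $C_K$. Choose a word $\mathbf c$ of class $s$ whose first $m_c$ letters are $c$. On generic fibres, and hence in $A_K$, we have $z_j1_{\mathbf c}=\sum_{i\leq m_c}X_i^j$.

By \eqref{hecke} and Lemma \ref{cyclotomic}, these $X_i$ are equal in $C_K$ to the images of the Jucys--Murphy elements of the Hecke algebra. Their $j$-th power sum is $\zeta_j1_{\mathbf c}$ for a central element $\zeta_j$ of $1_sB_K$. Since $1_s\in B_K1_{\mathbf c}B_K$, we obtain $\iota(\zeta_j)=z_j\iota(1_s)$, which is central.

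On the Specht module of a partition, $\zeta_j$ acts by the sum of $Q_c^{j\cdot\mathrm{content}}$ over the boxes. These sums determine the partition, as $Q_c$ is not a root of unity. So the $\zeta_j$, for all $c$ and $j$, generate the centre of $1_sB_K$, and the claim follows.

Now let $b$ be a primitive central idempotent of $B_K$ with $\iota(b)\neq0$. As $bB_K$ is a matrix algebra, $\iota(b)C_K=bB_K\otimes C'$, where $C'$ is its centraliser. By Lemma \ref{corner}, $B_K$ surjects onto a non-zero corner $be_\lambda B_Ke_\lambda\otimes C'$. Hence $C'=K$, and $\iota$ is surjective.

By Lemma \ref{simples} and \eqref{count}, $C_K$ has at least as many simple modules as $B_K$. So $\iota$ is also injective.
\end{proof}

\begin{theorem}\label{iso}
The map $\iota:B\to C$ is an isomorphism over $\OO$.
\end{theorem}

\begin{proof}
By Propositions \ref{C} and \ref{rational}, $B\subseteq C$ are symmetric orders in $B_K$. Let $t_B$ and $t_C$ be their forms. As $t_C$ is integral on $B$, we have $t_C=t_B(\zeta\,\cdot\,)$ for some $\zeta$ in the centre of $B$.

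Let $b$ be a block idempotent of $B$. It is central in $C$. By Lemma \ref{corner} and Corollary \ref{iota}, there is a non-zero idempotent $\epsilon=be_\lambda$ with $\epsilon B\epsilon=\epsilon C\epsilon$. Both $t_B$ and $t_C$ restrict to symmetrising forms on this algebra, so $\zeta\epsilon$ is a unit in it. As the centre of $bB$ is local, $\zeta b$ is a unit in $bB$.

Thus $\zeta$ is a unit, and $B$ is self-dual for $t_C$. Taking duals for $t_C$ gives $C=C^*\subseteq B^*=B$.
\end{proof}

We can now assemble the equivalence.

\begin{proof}[Proof of Theorem \ref{main}]
The critical scheme was found in Proposition \ref{crit}. By base change, Theorem \ref{iso} holds for every $\Lambda$. By Lemma \ref{simples} and \eqref{count}, $B=\End(\Gamma)$ has at least as many simple modules as $\Lambda G_n$. So $\Gamma$ is a progenerator, and the $D_z$ are all the simple modules.

By Proposition \ref{C} we obtain a functor
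\[
\mathbb F=\RHom(\cF,-):\MF(M,W)\to D^b_{fg}(B^{\rm op})\simeq D^b_{fg}(\Lambda G_n),
\]
sending $\cF_\lambda$ to $\Gamma_\lambda$. It is bijective on $\Hom^*(E,E')$ whenever $E\in\langle\cF\rangle$. By Proposition \ref{generation}, it therefore identifies the objects supported in $N$ with the perfect complexes.

Let $E$ and $E'$ be arbitrary. Take in turn the fibres of the $m$-th powers of the $n$ coefficients of $\chi_y$ acting on $E$. This gives a map $E_m\to E$ with $E_m$ supported in $N$. Its cone is an iterated extension of shifts $E[d]$ with $d\geq2m-n$. Both $\Hom^*(E,E')$ and $\Hom^*(\mathbb FE,\mathbb FE')$ are bounded below. So in any given degree, neither changes on replacing $E$ by $E_m$ for large $m$. Hence $\mathbb F$ is fully faithful.

Its image is triangulated and closed under summands. We show that it contains $D_z$, for $z\in\Fix_\lambda(\Bbbk)$, by decreasing induction on $\lambda$. The cohomology of $\mathbb F\mathcal S_z$ contains $D_z$ once. Its other composition factors are killed by $e_\mu$ for all $\mu\leq\lambda$, so they belong to later partitions and lie in the image. Therefore so does $D_z$.

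The image thus contains all projective modules and all modules of finite length. This suffices if $\Lambda$ is a field. If $\Lambda=\OO$ and $P$ is a lattice, then multiplication by $|G_n|$ on $P$ factors through a projective. So modulo perfect complexes $P$ is a summand of $P/|G_n|P$, and it too lies in the image.
\end{proof}

\begin{corollary}\label{blocks}
Let $\Lambda=R$, and let $\Hilb^F_1\subseteq\Hilb^F$ be the open and closed locus where $\tau$ is unipotent. Let $V_f^\bullet$ be a projective resolution of $V_f$. The objects of $\MF(M,W)$ supported in $\Hilb^F_1$ form a category equivalent to $\per(\operatorname{dg-End}_{G_n}(V_f^\bullet))$. Taking supports gives a bijection from the unipotent blocks of $RG_n$ to the connected components of $\Hilb^F_1$.
\end{corollary}

\begin{proof}
Every object splits along the connected components of $\Hilb^F$, and objects on different components are orthogonal. By properness each component contains a $\Gm$-fixed point, so by Lemma \ref{test} it supports a non-zero object. Each component thus corresponds to a non-empty sum of blocks.

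The coefficients of $\chi_\tau$ act on the series $s$ by evaluation at $s$. So $\Hilb^F_1$ corresponds to the series of $l$-elements, which make up the unipotent blocks. By \cite[Theorem 1.2]{Ber}, $V_f$ classically generates the derived category of these blocks, which gives the first claim.

Let $e$ be the order of $q$ in $R^\times$. On $\Hilb^F_1$ the eigenvalues of $\phi=F^*$ are powers of $q$, as one sees by filtering by powers of $\tau-1$. So $\chi_\phi$ is locally constant. At the ideal with monomial basis $(t-1)^iy^j$ given by a partition, the eigenvalues are the $q^{i-j}$, and they determine its $e$-core. So there are at least as many components as there are $e$-cores of partitions of $n$. By \cite{FoS,Bro} this is the number of unipotent blocks. Hence each component corresponds to a single block.
\end{proof}

\end{document}
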